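# Simply connected positively curved 9-manifolds in a single homotopy type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that infinitely many pairwise non-homeomorphic closed manifolds of positive sectional curvature are homotopy equivalent to $\mathbb CP^2\times S^5$. This answers Yau's finiteness question negatively for simply connected manifolds. The metrics may be chosen to collapse with $0<\sec\le 1$ and bounded diameter. More generally, a principal circle bundle over $\mathbb CP^2\times\mathbb CP^2$ admits positive sectional curvature if its Euler class is non-zero on both factors.

## 0. Introduction

By the differentiable sphere theorem, a closed simply connected $n$-manifold with $\frac14<\sec\le1$ has only one possible diffeomorphism type. Yau asked whether a trace of this rigidity survives under the bare assumption $\sec>0$ ([Ya], cf. [FR2]):

(0.1) Does each homotopy type contain only finitely many diffeomorphism types of closed manifolds of positive sectional curvature?

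Under a fixed pinching $0<\delta\le\sec\le1$ there are several affirmative results. They cover even dimensions (Klingenberg, Cheeger), simply connected manifolds with finite $\pi_2$ ([FR1], [PT]), and $5$-manifolds whose fundamental group has a center of large index ([FR2], Corollary 0.3). The classical families of Aloff–Wallach, Eschenburg and Bazaikin are infinite because of unbounded torsion in cohomology, which also changes the homotopy type.

Recently Ottenburger [Ot] answered (0.1) negatively with $5$-manifolds whose fundamental group is a non-trivial cyclic group. The fundamental group is essential there, because homotopy equivalent closed simply connected $5$-manifolds are diffeomorphic (Smale, Barden). In this paper we settle the simply connected case.

**Theorem A.** *There are infinitely many pairwise non-homeomorphic closed $9$-manifolds $N_1,N_2,\dots$ of positive sectional curvature, all homotopy equivalent to $\mathbb CP^2\times S^5$.*

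The $N_k$ are distinguished by their first Pontryagin classes. The $\pi_2$-finiteness theorem of [FR1] and [PT] needs only bounds on $|\sec|$ and the diameter. The next result shows that its hypothesis on $\pi_2$ cannot be traded for a fixed homotopy type together with positive curvature.

**Theorem B.** *The metrics in Theorem A can be chosen so that $0<\sec\le1$ and $N_k$ converges, in the Gromov–Hausdorff sense, to a Riemannian metric on $\mathbb CP^2\times\mathbb CP^2$. In particular, the diameters are uniformly bounded.*

For positive integers $a,b$, put
$$M_{a,b}=(S^5\times S^5)/H,\qquad H=\{(z,w)\in T^2:\ z^aw^b=1\},$$
where $T^2$ acts by the two Hopf actions. Up to diffeomorphism, these are all the circle bundles over $\mathbb CP^2\times\mathbb CP^2$ whose Euler class is non-zero on both factors. They are known to carry Einstein metrics ([WZ]).

Let $g$ be the metric on $M_{a,b}$ induced by the Cheeger deformation of $S^5\times S^5$ along the diagonal $SU(3)$. Let $g_\lambda$ be obtained from $g$ by a further Cheeger deformation, with parameter $\lambda$, which shrinks the fibers (see Section 2). Theorems A and B follow from

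**Theorem C.** *Every $M_{a,b}$ admits a metric of positive sectional curvature. In fact, for all sufficiently large $\lambda$, the metric $g_\lambda$ is a $C^\infty$-limit of such metrics.*

Perturbing a Cheeger deformation to positive curvature was first achieved on $S^2\times S^2$ by Brendle and Hung [BH]. Our source of positivity is due to Guo, Fang and Lu [GFL]: a perturbation which oscillates along short circle fibers contributes a large second order term through the Gauss equation. Ottenburger [Ot] treated the circle bundles over $S^2\times S^2$ by Codazzi interpolation and a second order correction, and we use devices of both kinds. Deforming an inverse metric along a non-isometric action appears in [DHZ].

We now outline the proof of Theorem C. The zero curvature planes of $g$ are tangent to flat tori of two kinds (compare [LP] for $S^7\times S^7$). Each kind presents a difficulty which is absent over $S^2\times S^2$.

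Tori of the first kind lie over $c\times c$, where $c$ is a geodesic of $\mathbb CP^2$. The relevant averages of a perturbation over these tori are X-ray transforms from a $4$-manifold to a $6$-dimensional space of geodesics, so they cannot be prescribed freely. We add a small Cheeger deformation along $SO(3)\subset SU(3)$, which makes the tori drift through their family. Positivity is then needed only on average along the drift, and a Hahn–Banach argument in the manner of [Su] supplies it.

Tori of the second kind fill a hypersurface, with a circle of them through each point. The deformation along $SO(3)$ removes all but those on which a certain function vanishes. On each circle this function is a polynomial of degree at most six, while a symmetric tensor has five coefficients available for interpolation. We show that all six roots lie on the circle only along a single orbit, and that this orbit can be avoided.

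**Remark 0.2.** The proof gives no uniform positive lower bound for the curvature. We make no claim about (0.1) for uniformly pinched metrics.

The paper is organized as follows.

Part I. Proofs of Theorems A and B by assuming Theorem C

§1. The manifolds $N_k$

Part II. Proof of Theorem C

§2. Preparations

§3. Planes of the first kind

§4. Planes of the second kind

§5. Completion of the proof of Theorem C

# Part I. Proofs of Theorems A and B by assuming Theorem C

## 1. The manifolds $N_k$

### a. Proof of Theorem A by assuming Theorem C

Projection to the first factor presents $M_{a,1}$ as the sphere bundle of $\eta=3\ell^{\otimes a}$ over $\mathbb CP^2$, where $\ell$ is a Hopf line bundle. Let $u=c_1(\ell)$. By the Gysin sequence, $H^4(M_{a,1};\mathbb Z)=\mathbb Zu^2$. The stable tangent bundle is pulled back from $T\mathbb CP^2\oplus\eta$, and so
$$p_1(M_{a,1})=3(1+a^2)u^2 .$$
Rational Pontryagin classes are topological invariants ([No]). Hence the $M_{a,1}$ are pairwise non-homeomorphic.

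The group $\widetilde{KO}(\mathbb CP^2)\cong\mathbb Z$ is generated by $\ell$ and detected by $p_1$. Its quotient by stable fiber homotopy equivalence is $\mathbb Z_{24}$ ([AW]). The class of $\eta$ is $3a^2$, which is divisible by $24$ when $4\mid a$. Fibrations with fiber $S^5$ over a $4$-complex are in the stable range. Thus $N_k=M_{4k,1}$ is homotopy equivalent to $\mathbb CP^2\times S^5$, and it is positively curved by Theorem C. ∎

### b. Proof of Theorem B by assuming Theorem C

Let $\tilde g$ be the Cheeger deformed metric on $S^5\times S^5$. It does not depend on $a,b$, and $T^2$ acts freely and isometrically. The metric $g_\lambda$ is a quotient of the product of $\tilde g$ with a circle of length $2\pi/\sqrt\lambda$. By O'Neill's formula,
$$\sec_{g_\lambda}\le\max\sec_{\tilde g}+3\max\frac{|\nabla W|^2}{|W|^2},$$
where $W$ runs over the non-zero Killing fields of $T^2$. This bound is finite and independent of $a,b,\lambda$. Moreover, $g_\lambda$ submerses onto the fixed manifold $(S^5\times S^5,\tilde g)/T^2$ with fibers of length at most $2\pi/\sqrt\lambda$.

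On $N_k$ choose a large $\lambda\ge k$ and a positively curved metric sufficiently close to $g_\lambda$. Rescaling by one constant completes the proof. ∎

# Part II. Proof of Theorem C

## 2. Preparations

Write $M=M_{a,b}$ and $n=a+b$. The group $U(3)$ acts diagonally on $M$. Its center rotates the fibers with kernel $\mathbb Z_n$. We denote the generator of the center by $\partial_\theta$, and the Lie derivative along it by a dot. On $\mathfrak{su}(3)$ we use $\langle X,Y\rangle=-\frac12\operatorname{tr}XY$.

### a. The background metric

Using the round metrics, we regard a covector at $[x,y]\in M$ as a pair $\alpha=(\alpha',\alpha'')$ of tangent vectors with $b\langle\alpha',ix\rangle=a\langle\alpha'',iy\rangle$. Define $\mu(\alpha)\in\mathfrak{su}(3)$ by
$$\langle\mu(\alpha),W\rangle=\langle\alpha',Wx\rangle+\langle\alpha'',Wy\rangle.$$
The metric $g$ is given on covectors by
$$|\alpha|^2=|\alpha'|^2+|\alpha''|^2+|\mu(\alpha)|^2 .$$
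It is a Riemannian quotient of $S^5\times S^5\times SU(3)$. So if $\alpha,\beta$ is an orthonormal basis of a plane $\sigma$, then
$$\sec_g(\sigma)\ \ge\ |\alpha'\wedge\beta'|^2+|\alpha''\wedge\beta''|^2+\tfrac14|[\mu(\alpha),\mu(\beta)]|^2.\tag{2.1}$$

We regard planes as points of the Grassmann bundle of $T^*M$, on which we fix a Riemannian metric. Let $Z$ be the set where the right side of (2.1) vanishes.

**Lemma 2.2.**

(2.2.1) *$Z$ is a compact submanifold, and $\sec_g(\sigma)\ge c_0\operatorname{dist}(\sigma,Z)^2$ for some $c_0>0$.*

(2.2.2) *Each $\sigma\in Z$ annihilates $\partial_\theta$, and is tangent to an immersed flat totally geodesic torus whose tangent planes all lie in $Z$.*

*Proof.* The first two terms of (2.1) vanish exactly when $\sigma$ is spanned by $(v,0)$ and $(0,w)$, with $v,w$ unit vectors. Since $ab\neq0$, this forces $v\perp ix$ and $w\perp iy$. Such planes form a submanifold, whose tangent space is the kernel of the differential of $(\alpha'\wedge\beta',\alpha''\wedge\beta'')$.

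The moments
$$X=\mu(v,0)=vx^*-xv^*,\qquad Y=\mu(0,w)=wy^*-yw^*$$
lie in the adjoint orbit $\mathcal O$ of $\operatorname{diag}(i,-i,0)$. Locally they define a submersion to $\mathcal O\times\mathcal O$. Elements of $\mathcal O$ are regular. Hence the commuting pairs form finitely many $6$-dimensional orbits, along which the differential of $[X,Y]$ has rank $6$.

Thus the right side of (2.1) is the squared norm of a map whose differential along $Z$ has kernel exactly $TZ$. This gives (2.2.1).

If $[X,Y]=0$, the geodesic with initial covector $(r_1v,r_2w)$ reaches
$$[\,e^{2r_1X+r_2Y}x,\ e^{r_1X+2r_2Y}y\,]\tag{2.3}$$
at time one, and $X,Y$ are conserved. So (2.3) maps every line of $\mathbb R^2$ to a geodesic, with speed given by a constant inner product. It is doubly periodic because $X$ and $Y$ have eigenvalues in $i\mathbb Z$. ∎

We call these tori *flats*. A *tensor* always means a smooth symmetric covariant $2$-tensor. Let $\partial_1,\partial_2$ be a parallel orthonormal frame on a flat, and let $q_{ij}$ be the components of a tensor $q$. We call $q$ *Codazzi* on the flat if
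$$\partial_1q_{12}=\partial_2q_{11},\qquad \partial_1q_{22}=\partial_2q_{12}.$$
The sum of a parallel tensor and a Hessian is Codazzi.

Let $\nu(\alpha)=\operatorname{Re}\mu(\alpha)\in\mathfrak{so}(3)$, and let $\nu_1,\nu_2$ be its values on the covectors $g(\partial_1,\cdot)$, $g(\partial_2,\cdot)$. These act on tensors by Lie differentiation, as fixed elements of $\mathfrak{so}(3)$. We define four functions on $Z$:
$$\begin{aligned}
\mathcal G(q)&=\tfrac14(\dot q_{12}^{\,2}-\dot q_{11}\dot q_{22}),\\
\mathcal L(q)&=\partial_1\partial_2q_{12}-\tfrac12\partial_1^2q_{22}-\tfrac12\partial_2^2q_{11},\\
\mathcal C(q)&=\nu_1(\partial_2q_{12}-\partial_1q_{22})+\nu_2(\partial_1q_{12}-\partial_2q_{11}),\\
\mathcal D(q)&=\tfrac12(\nu_1\nu_2+\nu_2\nu_1)q_{12}-\tfrac12\nu_1^2q_{22}-\tfrac12\nu_2^2q_{11}.
\end{aligned}$$
They depend only on the restrictions of $q$ to flats. Using a parallel frame which is not orthonormal multiplies all four by the same positive constant.

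### b. The two kinds of planes

We have $Z=Z_1\sqcup Z_2$, where $Z_1$ is defined by $X=\pm Y$.

*The first kind.* Let $U$ be the manifold of unitary $2$-frames $(x,v)$ in $\mathbb C^3$, and put $c(r)=x\cos r+v\sin r$. Let $\partial_s$ generate the $SO(2)$-action on $U$ which shifts $r$. With $I=[0,\pi/4]$, consider
$$U\times I\to M,\qquad (x,v,t)\mapsto[c(t),c(-t)].$$
The planes of $Z_1$ are exactly those spanned by the images of $\partial_t,\partial_s$. Indeed, if $X=Y$, then both points lie on one circle $c$ up to phases, and $H$ can be used to make the phases agree.

By (2.3), $\partial_t,\partial_s$ is a parallel frame. The corresponding covectors have moments $0$ and $\frac23X$, where $X=vx^*-xv^*$.

The map identifies $(U/\mathbb Z_n)\times(0,\pi/4)$ with the open set $0<|x^*y|<1$ in $M$. On this set, $\partial_t$ and $\partial_s$ span a $U(3)$-invariant plane field $E$.

*The second kind.* After changing signs, $X=i(P_1-P_2)$ and $Y=i(P_1-P_3)$, where $P_j=v_jv_j^*$ for a unitary basis $(v_1,v_2,v_3)$. We may normalize so that
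$$x=(v_1-v_2)/\sqrt2,\qquad y=(v_1-v_3)/\sqrt2 .$$
This identifies $Z_2$ with $U(3)/\mathbb Z_n$. It is a circle bundle over the hypersurface $\Sigma=\{|x^*y|=\frac12\}$, with fibers
$$v_j(z)=v_j+\zeta\,(v_1+v_2+v_3),\qquad \zeta=\tfrac13(z-1),\quad |z|=1.\tag{2.4}$$

Restoring the normalization in (2.3) by an element of $H$, we find that motion along a flat multiplies $v_1,v_2,v_3$ by phases with angles
$$(2r_1+r_2+br_0,\ -2r_1+br_0,\ -2r_2-ar_0),\qquad r_0=(r_2-r_1)/n .$$
These fill the identity component of the kernel of the character
$$\chi=(\chi_1,\chi_2,\chi_3)=(6n,\ 7a+2b,\ 2a+7b)\tag{2.5}$$
of the diagonal torus. Note that $\chi_1+\chi_2+\chi_3=15n$.

With respect to the basis $v_j$, the plane $E$ is real, while the covectors $(Xx,0)$ and $(0,Yy)$ are imaginary. Hence flats of the second kind are orthogonal to $E$.

Fix a small invariant neighborhood of $\Sigma$. We call a tensor $h$ *adapted* if $h(E^\perp,\cdot)=0$ on this neighborhood.

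### c. The deformation

For a small tensor $h$ and $\kappa,\lambda>0$, define a metric $g(h,\kappa,\lambda)$ on covectors by
$$|\alpha|^2_{g+h}+\kappa|\nu(\alpha)|^2+\lambda\,\alpha(\partial_\theta)^2 .$$
Setting $h=0$ and $\kappa=0$ gives $g_\lambda$.

Give $L=SO(3)\times S^1$ the bi-invariant metric scaled by $\kappa^{-1}$ and $\lambda^{-1}$ on the two factors. Give $M\times L$ the orthogonal sum of this metric and the metrics $l^*(g+h)$ on $M\times\{l\}$. Then $(m,l)\mapsto lm$ is a Riemannian submersion onto $g(h,\kappa,\lambda)$. No invariance of $h$ is required.

Let $\alpha_1,\alpha_2$ be a $g$-orthonormal basis of $\sigma$. The horizontal lifts at $l=1$ are $e_i+\xi_i$, where $e_i$ is the $(g+h)$-dual of $\alpha_i$ and
$$\xi_i=(\kappa\nu(\alpha_i),\ \lambda\alpha_i(\partial_\theta)).$$
Let $k(\sigma;h,\kappa,\lambda)$ be the unnormalized sectional curvature of this pair in $M\times L$. By O'Neill's formula, it suffices to make $k$ positive.

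Put $\gamma(\sigma)=|[\nu(\alpha_1),\nu(\alpha_2)]|$, and write $h_\xi$ for a Lie derivative. The slices $\{m\}\times L$ are totally geodesic, so the fundamental equations of $M\times L\to L$ give
$$k=R^{g+h}(e_1,e_2,e_2,e_1)+\tfrac14\kappa^3\gamma^2+T_1+T_2+T_3,\tag{2.6}$$
with the following terms.

- The Gauss term $T_1$ is $\frac\lambda4\big(\dot h(e_1,e_2)^2-\dot h(e_1,e_1)\dot h(e_2,e_2)\big)$, plus $\frac\kappa4$ times the same expression summed over an orthonormal basis of $\mathfrak{so}(3)$.
- The Codazzi term $T_2$ is a linear combination, with constant coefficients, of the quantities $(\nabla_{e_1}h_{\xi_i})(e_2,e_j)-(\nabla_{e_2}h_{\xi_i})(e_1,e_j)$. Here $\nabla$ is the connection of $g+h$.
- $T_3$ is such a combination of the quantities $h_{\xi_i\xi_j}(e_l,e_m)$ and $\langle h_{\xi_i}(e_l,\cdot),h_{\xi_j}(e_m,\cdot)\rangle$.

In particular, $k$ extends smoothly to $\kappa=0$. We write
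$$k(\sigma;h+\tau q)=k(\sigma;h)+\tau k_1[q]+\tau^2k_2[q]+O(\tau^3).$$

**Lemma 2.7.**

(2.7.1) *Let $h=0$, $\kappa=0$ and $\sigma\in Z$. If $\dot q$ is Codazzi on the flat of $\sigma$, then the differential of $k_1[q]$ at $\sigma$ and the number $k_2[q](\sigma)-\lambda\mathcal G(q)(\sigma)$ are independent of $\lambda$.*

(2.7.2) *If $h=0$ and $\sigma\in Z$, or if $h$ is adapted and $\sigma\in Z_2$, then*
$$k_1[q]=\mathcal L(q)+\kappa\,\mathcal C(q)+\kappa^2\mathcal D(q).$$

(2.7.3) *If $h$ is small and adapted and $\kappa\le1$, then near $Z_2$*
$$|k(\sigma;h)-k(\sigma;0)|\le C(\lambda)\,\|h\|_{C^4}\operatorname{dist}(\sigma,Z_2)^2 .$$

*Proof.* (2.7.1) When $\kappa=0$, the $\xi_i$ vanish on $Z$. The contribution of $T_3$ to $k_1$ is quadratic in the $\xi_i$. That of $T_2$ is a sum of products of some $\alpha_i(\partial_\theta)$ with a Codazzi expression in $\dot q$. The latter vanishes at $\sigma$, because the flat is totally geodesic. So neither term contributes to the differential. At $\sigma$ itself $T_2=T_3=0$, and $T_1$ contributes $\lambda\mathcal G(q)$ to $k_2$.

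(2.7.2) Let $F$ be the flat of $\sigma$. In both cases $F\times L$ is totally geodesic and carries the product metric. This is clear if $h=0$. If $h$ is adapted, then near $\Sigma$ the difference $(g+l^*h)^{-1}-g^{-1}$ is a section of $\operatorname{Sym}^2E$. As a Hamiltonian it vanishes to second order at covectors annihilating $E$, so the geodesics of $F\times L$ are unchanged.

The curvature of $F\times L$ takes values in $TL$. Hence the variation of $e_i\in TM$ does not contribute to $k_1$. By the Gauss equation, $k_1$ is therefore the intrinsic first variation on $F\times L$. The variation of the metric has only $F$-components, so the standard linearization gives
$$k_1=\tfrac12(D_1D_2+D_2D_1)q_{12}-\tfrac12D_1^2q_{22}-\tfrac12D_2^2q_{11},\qquad D_i=\partial_i+\kappa\nu_i .$$
This is the stated formula.

(2.7.3) The difference is $O(\|h\|_{C^4})$ in $C^2$, so it suffices to show that it vanishes to second order along $Z_2$. A tangent plane of a flat totally geodesic surface is a zero and a critical point of the sectional curvature. (For derivatives in the base point, use the second Bianchi identity.) This handles the first term of (2.6).

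Let $\rho=\operatorname{dist}(\sigma,Z_2)$. The $E$-components of $e_1,e_2$ are $O(\rho)$. The same holds in $C^1$ for their parallel translates along short geodesics tangent to $\sigma$, since these components vanish identically when $\rho=0$. All Lie derivatives of $h$ along $L$ are adapted. Hence $T_1,T_2,T_3=O(\rho^2)$. ∎

## 3. Planes of the first kind

The goal of this section is

**Proposition 3.1.** *There are adapted tensors $q,q'$ and $\delta>0$ such that $q$ is Codazzi on all flats of the first kind, and*
$$\mathcal G(q)+\tfrac\delta2\mathcal D(q)+\mathcal L(q')>0\quad\text{on }Z_1 .$$

We use the frame $\partial_t,\partial_s$, and write $A\,dt^2+2B\,dt\,ds+C\,ds^2$ for the restriction of a tensor. All functions on $U$ will be $\mathbb Z_n$-invariant. Let $\mathcal F=U/SO(2)$ be the $7$-manifold of oriented horizontal great circles of $S^5$. Let $\langle\,\cdot\,\rangle$ denote the average over $SO(2)$.

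Let $V$ be the vector field on $U$ whose value at $(x,v)$ is the action field of $\frac23\operatorname{Re}X$. The matrix $\operatorname{Re}X$ is constant along $V$, and $V$ commutes with $\partial_s$ and $\partial_\theta$. Thus $V$ descends to $\mathcal F$, and
$$\mathcal D(q)=-\tfrac12V^2A.$$

### a. An inequality on the space of circles

**Lemma 3.2.** *There are $\mathbb Z_{4n}$-invariant real polynomials $\varphi_1,\varphi_2$ on $S^5$ and a $\mathbb Z_{4n}$-invariant $w\in C^\infty(\mathcal F)$ such that, with $u_i=\langle\dot\varphi_i\rangle$,*
$$u_1^2-u_2\dot w-V^2w>0\quad\text{on }\mathcal F .$$

*Proof.* We first find the zeros of $V$ on $\mathcal F$. These are the circles $c$ whose real plane is preserved by $\operatorname{Re}X$.

If $\operatorname{Re}X=0$, then $X$ has real unit eigenvectors $p_\pm$ for the eigenvalues $\pm i$. After a shift, $c(r)=e^{i\theta}(e^{ir}p_++e^{-ir}p_-)/\sqrt2$, so that $c^Tc=e^{2i\theta}\cos2r$.

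If $\operatorname{Re}X\ne0$, then its kernel is a complex line, so it rotates the plane of $c$ with non-zero speed. It is then a non-zero multiple of $X$. Thus $X$ is real, $c$ is a real circle times a phase, and $c^Tc=e^{2i\theta}$.

In both cases $\Phi(x)=(x^Tx)^{2n}$ has non-zero average over $c$. Take $\varphi_1+i\varphi_2=\Phi$ provisionally. Since $\dot\Phi=4ni\,\Phi$, we have $\dot u_1=-4nu_2$, and so
$$u_1^2+(u_2\dot u_1)^2>0\quad\text{wherever }V=0.\tag{3.2.1}$$

We claim that, after an arbitrarily small smooth invariant perturbation of $\varphi_1$,
$$(u_1,Vu_1,\dots,V^7u_1)\ne0\quad\text{wherever }V\ne0.\tag{3.2.2}$$
Let $V(c)\neq0$, and let $\xi$ be the Killing field $\frac23\operatorname{Re}X$ on $S^5$. Then $V^ju_1(c)$ is the average of $\xi^j\partial_\theta\varphi_1$ over $c$. Choose a point of $c$ where $\xi$ is not tangent to $c$. Near it, choose a function $y$ vanishing on $c$ with $\xi y\ne0$ and $\partial_\theta y\ne0$.

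Multiply $y^{j+1}$ by a small non-negative bump function and sum over $\mathbb Z_{4n}$. Only the translates by $\pm1$ meet $c$, and they contribute equally. For this test function, $V^iu_1(c)=0$ for $i<j$ and $V^ju_1(c)\ne0$.

The eight functionals in (3.2.2) are therefore independent. Since $\dim\mathcal F=7$, Sard's and Baire's theorems give the claim. We keep the perturbation small enough to preserve (3.2.1).

Suppose that no $w$ exists for these $\varphi_1,\varphi_2$. By the Hahn–Banach theorem, there is a probability measure $m$ on $\mathcal F/\mathbb Z_{4n}$ such that
$$\int u_1^2\,dm\le0,\qquad \int(u_2\dot w+V^2w)\,dm=0\quad\text{for all }w.$$
So $u_1=0$ on $\operatorname{supp}m$. If a function $f$ vanishes on $\operatorname{supp}m$, then taking $w=f^2$ shows that $Vf$ does too. By (3.2.2), it follows that $V=0$ on $\operatorname{supp}m$. Now $w=u_1u_2\dot u_1$ gives $\int(u_2\dot u_1)^2dm=0$, which contradicts (3.2.1).

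Thus $w$ exists. The inequality is strict, so we may replace $\varphi_1$ by a $C^1$-close invariant polynomial. ∎

### b. The two ends of $I$

Put $(x',y')=(c(\pi/4),c(-\pi/4))$. This is again a unitary $2$-frame, and the orbit $t=\pi/4$ in $M$ is the quotient of the space of such frames by $H$.

**Lemma 3.3.** *For each $\mathbb Z_{4n}$-invariant real polynomial $\varphi(x)$, there is an $H$-invariant real polynomial $\psi(x',y')$ with $\langle\psi\rangle=\langle\varphi\rangle$.*

*Proof.* Decompose the polynomials on $U$ into irreducible representations of $U(2)$, acting from the right. Consider a summand in which $\varphi$ has a non-zero component. Its central weight $m$ lies in $4n\mathbb Z$. As an $SU(2)$-module it consists of the spherical harmonics of some degree $j$ on $S^2$.

The tori which are diagonal for $(x,v)$ and for $(x',y')$ both rotate $S^2$ about axes perpendicular to the axis of $SO(2)$. For either torus, the $SO(2)$-average of the weight vector $Y_j^l$ is non-zero exactly when $Y_j^l$ is non-zero on its equator, that is, when $j-l$ is even.

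Since $\varphi$ does not depend on $v$, its component has the even weight $l=m/2$. If this component has non-zero average, then $j$ is even and $j\ge|m|/2$.

The vectors of weights $(ma/n,\,mb/n)$ in $(x',y')$ are $H$-invariant. They correspond to $l'=m(a-b)/2n$, which is even and satisfies $|l'|\le j$. So such a vector exists and has non-zero average. The $SO(2)$-invariants in the summand form a line, so a multiple of this vector has the required average. Sum over the summands and take the real part. ∎

**Lemma 3.4.** *Let $\varphi,\psi$ be as in Lemma 3.3.*

(3.4.1) *The functions $t^2$, $\varphi$ and $t\,\partial_s\varphi$ are smooth on $M$ near $t=0$. The functions $(\frac\pi4-t)^2$, $\psi$ and $(\frac\pi4-t)\,\partial_s\psi$ are smooth on $M$ near $t=\frac\pi4$.*

(3.4.2) *Any $A,B,C\in C^\infty(M)$ are the components on $Z_1$ of an adapted tensor.*

*Proof.* (3.4.1) Near $t=0$, the pair $(x,tv)$ gives tubular coordinates modulo $\mathbb Z_n$, and $t\,\partial_s\varphi=d\varphi_x(tv)$. Near $t=\frac\pi4$, tubular coordinates are given by
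$$(x',y',\omega)\mapsto\Big[x'\cos|\omega|+\omega y'\tfrac{\sin|\omega|}{|\omega|},\ \ y'\cos|\omega|+\bar\omega x'\tfrac{\sin|\omega|}{|\omega|}\Big],$$
where $\omega\in\mathbb C$ and $(z,w)\in H$ multiplies $\omega$ by $z/w$. Our parametrization is the slice $\omega=\frac\pi4-t$. The last function is the restriction of the smooth $H$-invariant function $d\psi(-\omega y',\bar\omega x')$.

(3.4.2) A tangent vector of $M$ projects to two tangent vectors of $\mathbb CP^2$, with moments $\mu',\mu''\in\mathfrak{su}(3)$. The invariant tensors $|\mu'|^2$, $|\mu''|^2$ and $\langle\mu',\mu''\rangle$ restrict to
$$(ds+dt)^2,\qquad (ds-dt)^2,\qquad (ds+dt)(ds-dt).$$
Take a combination of them with smooth coefficients. Near $\Sigma$, use a cutoff function to replace it by its composition with the orthogonal projection to $E$. ∎

**Lemma 3.5.** *Let $\Gamma\in C^\infty(U\times I)$ be $\mathbb Z_n$-invariant. Suppose that its two moments $\int_It\langle\Gamma\rangle\,dt$ and $\int_I(\frac\pi4-t)\langle\Gamma\rangle\,dt$ are positive on $\mathcal F$. Then $\Gamma+\mathcal L(q')>0$ for some adapted tensor $q'$.*

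*Proof.* Let $C_0(t)$ equal $-\Lambda t^2$ near $0$ and $-\Lambda(\frac\pi4-t)^2$ near $\frac\pi4$. For large $\Lambda$, the function $\Gamma_1=\Gamma-\frac12C_0''$ is positive near the ends. It has the same moments as $\Gamma$.

Choose positive functions $b_1(t),b_2(t)$, concentrated near the two ends of $I$, so that all moment vectors of $\Gamma$ lie in the open cone spanned by theirs. Let $\beta(t)$ be a cutoff function equal to $1$ near the ends. If its support is small enough, there are unique $a_1,a_2\in C^\infty(\mathcal F)$ for which
$$\Gamma_2=\beta\Gamma_1+(1-\beta)(a_1b_1+a_2b_2)$$
has the same moments as $\Gamma$, and they are positive. So $\Gamma_2>0$.

The difference $\Gamma_1-\Gamma_2$ vanishes near the ends and has zero moments. Hence its average over $s$ equals $\frac12\partial_t^2C_1$, and the remainder equals $\frac12\partial_s^2A_1$, where $A_1$ and $C_1$ vanish near the ends. By Lemma 3.4 there is an adapted $q'$ with components $(A_1,0,C_0+C_1)$. Then $\Gamma+\mathcal L(q')=\Gamma_2$. ∎

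### c. Proof of Proposition 3.1

Take $\varphi_i,w$ from Lemma 3.2 and the corresponding $\psi_i$ from Lemma 3.3. Let $\partial_s^{-1}$ denote the operator which subtracts the average and then takes the primitive of average zero.

Using a fixed cutoff function of $t$, choose $f$ on $U\times I$ with $\langle f\rangle=0$ and
$$f=t\,\partial_s^{-1}\varphi_1+\delta\,\partial_s^{-2}\varphi_2\ \text{ near }t=0,\qquad 
f=(t-\tfrac\pi4)\,\partial_s^{-1}\psi_1+\delta\,\partial_s^{-2}\psi_2\ \text{ near }t=\tfrac\pi4 .$$
Let $\eta(t)$ vanish near the ends, be symmetric about the midpoint of $I$, and have mean value $1$. Put
$$A=f_{tt}+\delta^{-1}\eta w,\qquad B=\langle\varphi_1\rangle+f_{ts},\qquad C=\delta\langle\varphi_2\rangle+f_{ss}.$$

Near $t=0$ these functions are $0$, $\varphi_1$ and $\delta\varphi_2+t\,\partial_s\varphi_1$, and similarly near $t=\frac\pi4$. By Lemma 3.4 they are the components of an adapted tensor $q$. It is Codazzi, since $B_t=A_s$ and $C_t=B_s$.

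Let $\Gamma=\mathcal G(q)+\frac\delta2\mathcal D(q)=\frac14(\dot B^2-\dot A\dot C-\delta V^2A)$. Integration by parts in $s$ gives
$$4\langle\Gamma\rangle=u_1^2-\eta\,(u_2\dot w+V^2w)+\tfrac12\,\partial_t^2\langle\dot f_s^{\,2}\rangle .$$
At both ends, $\langle\dot f_s^{\,2}\rangle$ and its $t$-derivative are $O(\delta)$. Hence both moments of $4\Gamma$ equal
$$\tfrac{\pi^2}{32}\,(u_1^2-u_2\dot w-V^2w)+O(\delta).$$
They are positive for small $\delta$, and Lemma 3.5 provides $q'$. ∎

## 4. Planes of the second kind

Let $R=\{\sigma\in Z_2:\gamma(\sigma)=0\}$. This is a compact $L$-invariant union of flats. The goal of this section is

**Proposition 4.1.** *There are tensors $p,p',p''$ on $M$ and a constant $C_1$ such that:*

(4.1.1) *$p$ is Codazzi on the flats in $R$, and on $Z_2$*
$$|\mathcal L(p)|+|\mathcal C(p)|\le C_1\gamma^{3/2},\qquad |\mathcal D(p)|\le C_1\gamma;$$

(4.1.2) *$\mathcal L(p'')=\mathcal C(p'')=0$ on $R$;*

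(4.1.3) *$\mathcal G(p)+\mathcal L(p')+\mathcal D(p'')>0$ on $R$.*

### a. The set $R$

For a frame $(v_1,v_2,v_3)$, let $S_{ij}=v_i^Tv_j$. The matrix $S$ is symmetric and unitary. Hence, if one of $S_{12},S_{13},S_{23}$ vanishes, then so does a second. Put
$$D=S_{12}S_{13}S_{23}.$$
It is invariant under $SO(3)$, and it changes only by phases along flats and along $\partial_\theta$.

The matrices $m_j=\operatorname{Im}P_j\in\mathfrak{so}(3)$ have sum zero, and $\operatorname{tr}(m_i^Tm_j)=\frac12(\delta_{ij}-|S_{ij}|^2)$. Since $[\operatorname{Re}X,\operatorname{Re}Y]=3[m_1,m_2]$, the Gram determinant of $m_1,m_2$ gives
$$\gamma^2=\text{const}\cdot\big(|S_{12}S_{13}|^2+|S_{12}S_{23}|^2+|S_{13}S_{23}|^2\big),\qquad |D|\le\text{const}\cdot\gamma^{3/2}.\tag{4.2}$$
Thus $R=\{D=0\}=R_1\cup R_2\cup R_3$, where $R_j$ is the submanifold on which $v_j$ is real up to a phase.

Let $\mathcal B\subset R$ be the set where $S$ is scalar. Since $\chi$ is non-trivial on the center, $\mathcal B$ meets each flat in a finite set.

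**Lemma 4.3.** *On a fiber (2.4), each $S_{ij}$ with $i\ne j$ is a non-zero polynomial in $z$ of degree at most $2$. If $D$ has six zeros on the fiber, counted with multiplicity, then they all lie in $\mathcal B$.*

*Proof.* Let $r_1,r_2,r_3$ be the row sums of $S$, and let $r$ be their sum. Then
$$S_{ij}(z)=S_{ij}+\zeta(r_i+r_j)+\zeta^2r .$$
If one of the three polynomials vanishes identically, then two do. This forces $r_1=r_2=r_3=0$, which is impossible because $S$ is invertible.

Suppose that there are six zeros. Then $r\neq0$, all roots lie on the circle $|1+3\zeta|=1$, and each root of one polynomial is a root of another. Take any zero as the base frame, and permute the indices so that $S_{12}=S_{13}=0$. Then $|r_1|=1$.

Denote the roots of $S_{12}$, $S_{13}$ and $S_{23}$ by $\{0,\zeta_2\}$, $\{0,\zeta_3\}$ and $\{\zeta_4,\zeta_5\}$. We have $\zeta_2+\zeta_3+\zeta_4+\zeta_5=-2$.

If $\zeta_2,\zeta_3$ are distinct and non-zero, they must be the roots of $S_{23}$. Comparing sums gives $r_1=0$, a contradiction.

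So the four numbers take only one non-zero value. This value is real, hence equal to $-\frac23$, and it occurs exactly three times. If $\zeta_2$ or $\zeta_3$ is zero, then $r_1=-r/3$ and $S_{23}=4r/9$. This gives $|S_{23}|=\frac43$, which is impossible. Hence $\zeta_4$ or $\zeta_5$ is zero. Then $S_{23}=0$ and $r_1=r_2=r_3$, so $S$ is scalar. ∎

### b. Interpolation

By a *form on $Z_2$* we mean a smooth assignment of a symmetric bilinear form to each plane of $Z_2$. In the parallel frame corresponding to $(Xx,0)$, $(0,Yy)$, a form is a triple of functions. A tensor on $M$ restricts to a form, but most forms do not arise in this way.

Let $\mathcal I$ be the ideal of functions locally generated by $\operatorname{Re}D$ and $\operatorname{Im}D$. It is preserved by differentiation along flats and along $L$.

**Lemma 4.4.** *Let $Q$ be a form on $Z_2$.*

(4.4.1) *Some tensor on $M$ agrees with $Q$ on $R$.*

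(4.4.2) *If $Q$ vanishes near $\mathcal B$, then some tensor on $M$ agrees with $Q$ modulo $\mathcal I$.*

*Proof.* The circle (2.4) fixes the point $[x,y]$. Each of the covectors $(Xx,0)$ and $(0,Yy)$ has a non-zero fixed component and a non-zero component of weight one. They lie in different factors, so their orbits span two independent $3$-dimensional spaces. Consequently, the restrictions of symmetric bilinear forms at $[x,y]$ are exactly the triples of real trigonometric polynomials of degree at most $2$ on the fiber.

Let $\Delta$ be a smooth complex function, defined near a fiber, whose zeros on that fiber have total order $d\le5$. We use the Malgrange division theorem ([Hö], Theorem 7.5.6). It says that near a zero of order $j$, each smooth complex function is a smooth multiple of $\Delta$ plus a polynomial of degree less than $j$ in the fiber coordinate, with coefficients smooth on the base.

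So the germs of functions along the fiber, modulo $\Delta$, form a finitely generated module over the germs on $\Sigma$. Its reduction at the base point is the $d$-dimensional space of jets at the zeros. By Hermite interpolation, $z^{-2},\dots,z^2$ span this space. By Nakayama's lemma, they generate the module. Taking real parts, every real function near the fiber is a trigonometric polynomial of degree at most $2$ with smooth coefficients, modulo $\operatorname{Re}\Delta$ and $\operatorname{Im}\Delta$.

For (4.4.1), take $\Delta=S_{12}S_{13}$, which vanishes on $R$ and has $d\le4$. For (4.4.2), take $\Delta=D$. By Lemma 4.3, either $d\le5$, or $Q$ vanishes near all zeros of $D$ on the fiber. In the latter case the zero tensor works locally.

Finally, patch the local solutions by a partition of unity on $\Sigma$, and extend to $M$. ∎

### c. Proof of Proposition 4.1

Functions on $U(3)$ which are right invariant under $\ker\chi$ descend to $Z_2$ and are constant on flats. For a complex function $G$ of this kind, let $Q_G$ be the form
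$$\begin{pmatrix}\operatorname{Re}G&\operatorname{Im}G\\ \operatorname{Im}G&-\operatorname{Re}G\end{pmatrix}$$
in a fixed $U(3)$-invariant orthonormal frame. It is parallel on each flat, and $\mathcal G(Q_G)=\frac14|\dot G|^2$.

*Step 1. An $SO(3)$-invariant form.* Put
$$G=S_{11}^{\chi_1}S_{22}^{\chi_2}S_{33}^{\chi_3}.$$
If $\chi_j=\chi_l$ with $j\ne l$, which happens for at most one pair, replace $S_{jj}S_{ll}$ in this product by $S_{jj}S_{ll}-S_{jl}^2$. Then $G$ is invariant under $SO(3)$ and $\ker\chi$, and $\dot G=30ni\,G$. On $R$ it vanishes only where $|S_{jl}|=1$ for some pair with $\chi_j\ne\chi_l$.

We claim that there is an $SO(3)$-invariant function $f$ on $Z_2$ such that $Q_G+\operatorname{Hess}f$ vanishes near $\mathcal B$. Here the Hessian is taken along flats.

The flats are the fibers of a principal torus bundle. Over a small open set of the base, $\mathcal B$ lies in finitely many disjoint discs of the fiber. On each disc take $f(y)=-\frac12Q_G(y,y)$ in affine coordinates $y$, and cut it off. Patch by a partition of unity on the base, and average over $SO(3)$. This proves the claim.

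*Step 2. The zeros of $G$.* We describe the construction on $W=\{|S_{23}|^2>\frac12\}$, assuming $\chi_2\ne\chi_3$. The analogous sets for the other pairs are disjoint from $W$ and are treated in the same way. Note that $R\cap W=R_1\cap W$.

Choose an invariant orthonormal frame whose first member has moment proportional to $X+Y=i(3P_1-\mathrm{Id})$. Then $\nu_1$ is a constant multiple of $m_1$, so (4.2) gives
$$|\nu_1|\le\text{const}\cdot\gamma\quad\text{on }W.\tag{4.5}$$

On $R\cap W$, the element $\nu_2$ is a non-zero infinitesimal rotation about the real axis $v_1$. After normalization it generates a circle action on $R\cap W$, which we call the *drift*. The drift commutes with the diagonal torus and preserves $\nu_2$ and $G$.

Where $|S_{23}|=1$, the drift multiplies the frame by $\operatorname{diag}(1,e^{ir},e^{-ir})$. Since $\chi_2\ne\chi_3$, its orbits there cover the orbits of $\partial_\theta$, modulo flats.

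Choose a real function $P$ on $U(3)/\ker\chi$ which is non-constant on every orbit of $\partial_\theta$. For instance, take $\operatorname{Re}\sum_js_j^{\,j}$, where the $s_j$ are finitely many functions of type $\chi$ with no common zero. Multiply $P$ by a cutoff function of $|S_{23}|$ which is supported in $W$ and equal to $1$ near $|S_{23}|=1$.

Let $Q'$ be the form with entries $Q'_{11}=Q'_{22}=0$ and $Q'_{12}=\epsilon_0P$ in the new frame, summed over the relevant pairs. Put
$$Q=Q_G+\operatorname{Hess}f+Q' .$$
This form is Codazzi on every flat and vanishes near $\mathcal B$.

Adding a Hessian to a parallel form does not change the average of its determinant over a flat torus. So the average of $\mathcal G(Q)$ over a flat is
$$\bar{\mathcal G}=\tfrac14|\dot G+\epsilon_0\omega\dot P|^2,$$
where $\omega$ is a constant of modulus one on each $W$.

Near $|S_{23}|=1$, the function $\dot P$ is non-constant on each drift orbit, while $\dot G$ is constant on it. Away from these loci, $|\dot G|$ is bounded below on $R$. Hence, for small $\epsilon_0>0$, the drift average of $\bar{\mathcal G}$ is positive on $R\cap W$, and $\bar{\mathcal G}>0$ on the rest of $R$.

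*Step 3. The tensors.* By (4.4.2), choose $p$ agreeing with $Q$ modulo $\mathcal I$. By (4.2), the error contributes $O(\gamma^{3/2})$ to $\mathcal L,\mathcal C,\mathcal D$, and it vanishes on $R$. Since $Q$ is Codazzi, $\mathcal L(Q)=\mathcal C(Q)=0$. By the invariance of $G$ and $f$, and by (4.5),
$$\mathcal D(Q)=\tfrac12\epsilon_0(\nu_1\nu_2+\nu_2\nu_1)P=O(\gamma).$$
This proves (4.1.1).

Solving a Poisson equation on each flat gives a conformal form whose $\mathcal L$ equals $\bar{\mathcal G}-\mathcal G(Q)$. By (4.4.1), let $p'$ agree with it on $R$.

On $R\cap W$, solve
$$\tfrac12\nu_2^2w=\bar{\mathcal G}-(\text{drift average of }\bar{\mathcal G})$$
for $w$ with drift average zero. The solution is constant on flats. It has compact support in $R\cap W$, because $|\dot G|$ is drift invariant. By (4.4.1), let $p''$ agree on $R$ with the form whose only non-zero entry in the new frame is $p''_{11}=w$, again summed over the pairs.

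The values of $\mathcal L,\mathcal C,\mathcal D$ on $R$ depend only on restrictions to $R$, so (4.1.2) holds. The sum in (4.1.3) is the drift average of $\bar{\mathcal G}$ on each $R\cap W$, and is $\bar{\mathcal G}$ elsewhere. It is therefore positive. ∎

## 5. Completion of the proof of Theorem C

Fix the tensors of Propositions 3.1 and 4.1. Let $m_0>0$ be a lower bound for the expression in Proposition 3.1 on $Z_1$, and for that in (4.1.3) on $R$.

By (2.7.1) there is a constant $C_0$, independent of $\lambda$, which bounds $|dk_1|$ and $|k_2-\lambda\mathcal G|$ at $h=0$, $\kappa=0$. This holds for $q$ on $Z_1$ and for $p$ on $R$. Fix any $\lambda$ with
$$\lambda m_0>C_0+\frac{(C_0+1)^2}{c_0}+1.\tag{5.1}$$

### a. Removing the planes of the first kind

For small $\tau>0$, put
$$h=\tau q+\tau^2\lambda q',\qquad \kappa^2=\tfrac12\delta\lambda\tau .$$
Since $q$ is Codazzi, (2.7.2) gives, on $Z_1$,
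$$\tau k_1[q]=\tau\kappa^2\mathcal D(q)=\tau^2\lambda\,\tfrac\delta2\mathcal D(q).$$

Let $\sigma$ have distance $\rho$ from $Z_1$. Expand $k$ about $h=0$ and about a nearest point of $Z_1$. Using (2.2.1) and Proposition 3.1, we get
$$k(\sigma;h)\ \ge\ c_0\rho^2-(C_0+o(1))\,\tau\rho+(\lambda m_0-C_0-o(1))\,\tau^2$$
as $\tau,\rho\to0$. By (5.1), $k>0$ on a fixed neighborhood of $Z_1$ for all small $\tau$.

Now let $\sigma$ have small distance $\rho$ from $Z_2$, and write $\gamma$ for the value of $\gamma$ at a nearest point of $Z_2$. The tensor $h$ is adapted. So (2.2.1), (2.6) and (2.7.3) give, for small $\tau$,
$$k(\sigma;h)\ \ge\ \tfrac12c_0\rho^2+\tfrac18\kappa^3\gamma^2.\tag{5.2}$$

Away from $Z$, the function $k$ converges uniformly to $\sec_g>0$. Thus, for all small $\tau$, we have $k(\sigma;h)>0$ outside $R$.

### b. Removing the planes in $R$

Consider
$$h_\epsilon=h+\epsilon p+\epsilon^2\lambda\,(p'+\kappa^{-2}p''),$$
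and now expand $k$ about $h$. By (2.7.2) and (4.1.2), the coefficient of $\epsilon^2$ on $R$ is
$$k_2[p]+\lambda\big(\mathcal L(p')+\mathcal D(p'')\big)+O(\kappa).$$

As $\tau\to0$, both $h$ and $\kappa$ tend to zero. We may therefore fix $\tau$ so small that the following hold:

- this coefficient exceeds $\lambda m_0-C_0-\frac12$ on $R$;
- $|dk_1[p]|<C_0+1$ on $R$;
- $\kappa\le1$ and $8C_1^2\kappa<\frac12$.

By (2.7.2) and (4.1.1), on $Z_2$ we have
$$|k_1[p]|\le C_1\gamma^{3/2}+C_1\kappa^2\gamma,$$
which is at most $2C_1\kappa^2\gamma$ near $R$. Combining this with (5.2), on a small neighborhood of $R$ and for all small $\epsilon>0$,
$$\begin{aligned}
k(\sigma;h_\epsilon)&\ge\tfrac12c_0\rho^2+\tfrac18\kappa^3\gamma^2-\epsilon\big((C_0+1)\rho+2C_1\kappa^2\gamma\big)+\epsilon^2\big(\lambda m_0-C_0-\tfrac12\big)\\
&\ge\epsilon^2\Big(\lambda m_0-C_0-\tfrac12-\frac{(C_0+1)^2}{2c_0}-8C_1^2\kappa\Big).
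\end{aligned}$$
This is positive by (5.1). Outside the neighborhood, $k(\sigma;h)$ has a positive minimum, so $k(\sigma;h_\epsilon)>0$ there as well when $\epsilon$ is small.

Hence $g(h_\epsilon,\kappa,\lambda)$ has positive sectional curvature. Taking $\tau$ small, and then $\epsilon$ small, makes it arbitrarily $C^\infty$-close to $g_\lambda$. This proves Theorem C. ∎

## References

[AW] J. F. Adams and G. Walker, *On complex Stiefel manifolds*, Proc. Cambridge Philos. Soc. 61 (1965).

[BH] S. Brendle and P. K. Hung, *A metric on $S^2\times S^2$ with positive sectional curvature*, arXiv:2608.19068.

[DHZ] S. Deng, Z. Hu and H. Zhang, *Positive sectional curvature and non-isometric circle actions on a family of eleven-spheres*, arXiv:2609.32680.

[FR1] F. Fang and X. Rong, *Positive pinching, volume and second Betti number*, Geom. Funct. Anal. 9 (1999); *The second twisted Betti number and the convergence of collapsing Riemannian manifolds*, Invent. Math. 150 (2002).

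[FR2] F. Fang and X. Rong, *Collapsed 5-manifolds with pinched positive sectional curvature*, arXiv:math/0608778.

[GFL] S. Guo, E. X. Fang and J. Lu, *A metric with positive sectional curvature on $S^2\times S^3$*, arXiv:2608.22133.

[Hö] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer.

[LP] X. Li and P. Petersen, *Positive sectional curvature on $S^7\times S^7$ and Riemannian submersions onto a factor*, arXiv:2612.08416.

[No] S. P. Novikov, *Topological invariance of rational Pontrjagin classes*, Dokl. Akad. Nauk SSSR 163 (1965).

[Ot] S. S. Ottenburger, *Geometric deformations and topology in positive sectional curvature*, arXiv:2612.13073.

[PT] A. Petrunin and W. Tuschmann, *Diffeomorphism finiteness, positive pinching, and second homotopy*, Geom. Funct. Anal. 9 (1999).

[Su] D. Sullivan, *Cycles for the dynamical study of foliated manifolds and complex manifolds*, Invent. Math. 36 (1976).

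[WZ] M. Wang and W. Ziller, *Einstein metrics on principal torus bundles*, J. Differential Geom. 31 (1990).

[Ya] S.-T. Yau, *Open problems in geometry*, Proc. Sympos. Pure Math. 54, Part 1 (1993).
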